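\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mor}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{A sharp form of Ilmanen's conjecture for the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the harmonic map flow coming out of a $0$-homogeneous map from $\R^n$ to a closed manifold. If the restriction of this map to $\Sp^{n-1}$ is in $W^{1,n-1}$, then every suitable weak solution has a bounded monotone relative entropy, and all its blow-ups and blow-downs are expanders. The solution may be singular, and no background expander is assumed. The exponent $n-1$ is optimal: for every target with conjugate points, we construct smooth solutions with data in $W^{1,p}$ for all $p<n-1$, none of whose blow-ups or blow-downs is an expander. So Ilmanen's conjecture for finite energy data is true in dimension $3$ and false in every higher dimension. We also show that every $0$-homogeneous map of locally finite energy is the initial condition of an expander.
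\end{abstract}
\maketitle

\section{Introduction}

Fix $n\geq3$ and a closed Riemannian manifold $N$ of dimension $d$, isometrically embedded in $\R^m$ with second fundamental form $A$. This paper is concerned with the harmonic map flow
\begin{equation}\label{hmf}
\partial_tu=\Delta u+A(u)(\nabla u,\nabla u)\quad\text{on }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
when $u_0(x)=\varphi(x/|x|)$ is $0$-homogeneous. We call $\varphi:\Sp^{n-1}\to N$ the \emph{link} of $u_0$. The map $u_0$ has locally finite energy exactly when $\varphi\in H^1(\Sp^{n-1},N)$.

If $u$ solves \eqref{hmf}, so does $u_\lambda(x,t):=u(\lambda x,\lambda^2t)$ for each $\lambda>0$. The solution is \emph{expanding} if $u_\lambda=u$ for all $\lambda$. In the variables $y=x/\sqrt t$ and $s=\log t$, the map $v(y,s):=u(x,t)$ satisfies
\begin{equation}\label{resc}
\partial_sv=\Delta_fv+A(v)(\nabla v,\nabla v),\qquad f(y):=\frac{|y|^2}4,\qquad\Delta_f:=\Delta+\frac y2\cdot\nabla,
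\end{equation}
and expanding solutions correspond to static solutions of \eqref{resc}. Formally, \eqref{resc} is the gradient flow of $\frac12\int|\nabla v|^2e^fdy$, but this integral diverges unless $\varphi$ is constant.

Solutions of \eqref{hmf} need not be unique \cite{GR11,GGM16}. Deruelle \cite{Der18}, referring to the discussion of the mean curvature flow in \cite[Lecture 2, Section F]{Ilm}, calls \emph{Ilmanen's conjecture} the statement that $u_\lambda$ subconverges to expanding solutions as $\lambda\to0$ and as $\lambda\to\infty$. He proves it by means of a relative entropy \cite[Theorems 1.1, 3.1 and 3.2]{Der18}. His argument uses three assumptions:
\begin{itemize}
\item the link is smooth;
\item the solution is smooth and satisfies $|\nabla^ku|\leq C_k(|x|^2+t)^{-k/2}$ for all $k\geq 1$;
\item some smooth expander is already known to come out of $u_0$.
\end{itemize}
For flows with values in a regular ball and smooth links, Li \cite{Li26} shows that the smooth solution is unique, hence expanding. For the mean curvature flow, a relative entropy is studied in \cite{DS18,BW19,Che22}. In particular, Bernstein and Wang \cite{BW19} treat Brakke flows that come out of a regular cone and are trapped between two expanders.

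We drop the second and third assumptions, and we weaken the first one as far as the Sobolev scale allows. We work with the \emph{suitable weak solutions} of Definition \ref{def-suit}. They include smooth solutions with no pointwise derivative bounds, as well as the solutions of Chen and Struwe \cite{CS89}. Set
\[
\mor(\varphi):=\limsup_{r\to0}\sup_{\omega\in\Sp^{n-1}}r^{3-n}\int_{\Sp^{n-1}\cap B(\omega,r)}|\nabla\varphi|^2.
\]
By H\"older's inequality, $\mor(\varphi)=0$ if $\varphi\in W^{1,n-1}$. When $n=3$, this covers every link of finite energy.

\begin{theo}[Ilmanen's conjecture for weak solutions]\label{thm-A}
There is $\varepsilon_*=\varepsilon_*(n,N)>0$ with the following property. Let $\varphi\in H^1(\Sp^{n-1},N)$ satisfy $\mor(\varphi)<\varepsilon_*$, and let $u$ be a suitable weak solution coming out of $u_0$. Then
\begin{equation}\label{diss}
\int_\R\int_{\R^n}|\partial_sv|^2e^f\,dy\,ds\leq C(n,N,\varphi).
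\end{equation}
Every sequence $\lambda_i$ tending to $0$ or to $\infty$ has a subsequence along which $u_{\lambda_i}$ converges to a suitable expanding solution coming out of $u_0$.
\end{theo}

The monotonicity formula behind \eqref{diss} is Theorem \ref{thm-ent}, and the mode of convergence is described in Theorem \ref{thm-conv}. Without a condition on the link, the conjecture is false, even for smooth solutions. Write $x=(\bar x,x_n)\in\R^{n-1}\times\R$.

\begin{theo}[Breathers]\label{thm-B}
Let $n\geq3$ and $\Lambda>1$, and assume that some geodesic of $N$ has a pair of conjugate points. Then there are a link $\varphi$ and a smooth solution $u:\R^n\times(0,\infty)\to N$ of the harmonic map flow such that:
\begin{enumerate}
\item $\varphi$ is smooth away from the two poles and $|\nabla\varphi|(\omega)\leq C/|\bar\omega|$, so that $\varphi\in W^{1,p}$ for all $p<n-1$;
\item $|\nabla u|\leq C(|\bar x|^2+t)^{-1/2}$, and $u(\cdot,t)\to u_0$ in $W^{1,p}_{loc}(\R^n)$ as $t\to0$ for all $p<n-1$;
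\item $u_\Lambda=u$, but $u$ is not expanding;
\item a smooth expanding solution also comes out of $u_0$.
\end{enumerate}
No blow-up or blow-down of $u$ is expanding. If $n\geq4$, then $\varphi\in H^1$, $\mor(\varphi)<\infty$ and $u$ is suitable.
\end{theo}

The hypothesis on $N$ holds for round spheres of dimension at least $2$, and for every metric on a closed manifold that is not aspherical. Together, the two theorems show that \emph{Ilmanen's conjecture for finite energy data holds if $n=3$ and fails if $n\geq4$}. They also show that $W^{1,n-1}$ cannot be replaced by any $W^{1,p}$ with $p<n-1$, and that smallness of $\mor(\varphi)$ cannot be replaced by finiteness.

It is known that an unstable expander can generate flows that are not self-similar: see \cite{Ilm,Che22} for the mean curvature flow and \cite{DOS26} for the Ricci flow. Those flows converge to the expander as $t\to0$. We instead take the product of a slightly unstable expander with a line, and we modulate the amplitude of the unstable mode log-periodically along that line. A related picture appears as speculation in \cite[Lecture 2, Section F]{Ilm}. There, White proposes to resolve two crossing planes in alternating ways along their common line, and Ilmanen asks about patterns that are invariant under a discrete group of homotheties.

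Although a given solution may fail to approach an expander, an expander always exists.

\begin{theo}[Existence of expanders]\label{thm-C}
For every $\varphi\in H^1(\Sp^{n-1},N)$ there is an expanding weak solution $u(x,t)=U(x/\sqrt t)$ such that $u(\cdot,t)\to u_0$ strongly in $H^1_{loc}$ as $t\to0$. The profile $U$ minimizes $\int|\nabla U|^2e^f$ on every ball for its own boundary values. It is smooth outside a closed set of Hausdorff dimension at most $n-3$.
\end{theo}

Existence was known for Lipschitz links homotopic to a constant \cite{DL18}, for small data \cite{GWY24}, and for data in a regular ball or a closed hemisphere \cite{Li26}. Our proof minimizes on large balls, as Ilmanen does for hypersurfaces \cite[Lecture 2, Section C]{Ilm}, and replaces his barriers by a Pohozaev inequality.

We do not claim that the limits in Theorem \ref{thm-A} are independent of the subsequence. We also leave open the case of continuous $H^1$ links for which $\mor(\varphi)$ is large.

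The paper is organized as follows. Section \ref{sec-max} defines suitable solutions and shows that any two of them are exponentially close at infinity. Section \ref{sec-ent} constructs the relative entropy and proves Theorem \ref{thm-A}. Sections \ref{sec-bre} and \ref{sec-exi} prove Theorems \ref{thm-B} and \ref{thm-C}.

\section{Suitable solutions and a maximum principle at infinity}\label{sec-max}

We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $B_R=B(0,R)$, $e(u)=\frac12|\nabla u|^2$ and $P_r(x,t)=\overline B(x,r)\times[t-r^2,t+r^2]$. The index $0$ stands for time, and repeated Latin indices are summed from $1$ to $n$. A \emph{weak solution} is a map $u:\R^n\times(0,\infty)\to N$ that is $H^1$ on bounded sets, solves \eqref{hmf} in the sense of distributions and has trace $u_0$ at $t=0$. Weak limits of solutions can lose energy, so we keep track of a measure together with the map.

\begin{defn}\label{def-suit}
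Let $\varphi\in H^1(\Sp^{n-1},N)$. A \textbf{suitable weak solution} is a weak solution $u$ together with a symmetric matrix $(\M_{\alpha\beta})_{0\leq\alpha,\beta\leq n}$ of Radon measures on $\R^n\times[0,\infty)$ such that the following hold, with $\mu:=\frac12\M_{ii}$.
\begin{enumerate}
\item[(S1)] The defect $\M_{\alpha\beta}-\langle\partial_\alpha u,\partial_\beta u\rangle dx\,dt$ is nonnegative definite. Moreover $\mu=\mu_t\,dt$, where $\mu_t(B_R)$ grows at most polynomially in $R$, uniformly for $t$ in bounded intervals.
\item[(S2)] For all $0\leq\theta\in C^1_c(\R^n\times[0,\infty))$ and $\xi\in C^1_c(\R^n\times(0,\infty),\R^n)$,
\[
\int\theta\,d\M_{00}+(\xi_i+\partial_i\theta)\,d\M_{0i}+\partial_i\xi_j\,d\M_{ij}-(\partial_t\theta+\dv\xi)\,d\mu\leq\int\theta(\cdot,0)e(u_0)\,dx.
\]
\item[(S3)] If $P_r(z)\subset\{t>0\}$ and $\mu(P_r(z))<\varepsilon_0r^n$, then in the interior of $P_{r/2}(z)$ the map $u$ is smooth, $|\nabla u|\leq1/r$ and $\mu=e(u)\,dx\,dt$.
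\end{enumerate}
Here $\varepsilon_0=\varepsilon_0(n,N)>0$ is fixed, and small enough for the $\varepsilon$-regularity theorems of \cite{Str88,CS89} to apply.
\end{defn}

This class is invariant under $u\mapsto u_\lambda$. When the defect vanishes, (S2) is a form of Feldman's stationarity condition \cite{Fel94}.

\begin{rk}\label{rk-ex}
(a) Let $u$ be smooth for $t>0$, with $u(\cdot,t)\to u_0$ in $H^1_{loc}$ and with energy growth as in (S1). Then $u$ is suitable with zero defect. Indeed, (S2) holds with equality, as one sees by multiplying \eqref{hmf} by $\theta\partial_tu+\nabla_\xi u$, and (S3) is the local form of Struwe's $\varepsilon$-regularity theorem \cite{Str88}. This covers the solutions described in the introduction in connection with \cite{Der18}.

(b) Limits of the penalized flows $u_k$ of \cite{CS89} are suitable, with $\M$ a weak limit of $\langle\partial_\alpha u_k,\partial_\beta u_k\rangle dx\,dt$. The maps $u_k$ satisfy (S2) with the penalization energy added to $\mu$, and that energy tends to $0$ in $L^1_{loc}$. For this and for (S3), see \cite{CS89,LW02}. The proofs below do not use (b).
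\end{rk}

\begin{lemma}\label{lem-energy}
Let $I(x_0):=\int e^{-\langle x-x_0\rangle}e(u_0)\,dx$. Every suitable solution satisfies, for almost every $t$,
\begin{gather}
\int e^{-\langle x-x_0\rangle}d\mu_t+\frac12\int_{\R^n\times[0,t]}e^{-\langle x-x_0\rangle}d\M_{00}\leq e^tI(x_0),\label{en1}\\
\mu_t(B_R)\leq C(n,\varphi)(R^2+t)^{\frac{n-2}2}.\label{en2}
\end{gather}
For every $t$, we have $u(\cdot,t)\in H^1_{loc}$ and
\begin{equation}\label{en3}
\int e^{-\langle x\rangle}|u(x,t)-u_0(x)|^2dx\leq2te^tI(0).
\end{equation}
\end{lemma}

\begin{proof}
Since $\M\geq0$, we have $|2\chi\partial_i\chi\,\M_{0i}|\leq\frac12\chi^2\M_{00}+4|\nabla\chi|^2\mu$ for $\chi\in C^1_c(\R^n)$. In (S2), take $\xi=0$ and let $\theta$ be $\chi^2$ times a cut-off function of time. For almost every $t$ this gives
\[
\int\chi^2d\mu_t+\frac12\int_{\R^n\times[0,t]}\chi^2d\M_{00}\leq\int\chi^2e(u_0)\,dx+4\int_0^t\!\!\int|\nabla\chi|^2d\mu_\tau\,d\tau.
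\]
The growth condition in (S1) allows us to take $\chi^2=e^{-\langle x-x_0\rangle}$, for which $4|\nabla\chi|^2\leq\chi^2$. Gronwall's lemma then gives \eqref{en1}.

Applying \eqref{en1} to $u_\lambda$, with $x_0=0$ and $\lambda^2$ comparable to $R^2+t$, gives \eqref{en2}. Finally, $|\partial_tu|^2dx\,dt\leq\M_{00}$. This yields \eqref{en3} by the Cauchy--Schwarz inequality. It also shows that $t\mapsto u(\cdot,t)$ is continuous in $L^2_{loc}$, so that \eqref{en2} bounds every time slice in $H^1_{loc}$.
\end{proof}

Since $N$ is compact, the component of $p-q$ normal to $N$ at $p$ is $O(|p-q|^2)$ for $p,q\in N$. Hence there is a constant $c_N$ such that
\begin{equation}\label{normal}
|\langle p-q,A(p)(X,X)\rangle|\leq c_N|p-q|^2|X|^2,\qquad p,q\in N,\quad X\in T_pN.
\end{equation}
This inequality is used in the same way in \cite{Der18}, following \cite{HM92}. The next lemma is the only place where $\mor(\varphi)$ enters.

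\begin{lemma}\label{lem-ext}
There is $\varepsilon_*(n,N)>0$ such that, if $\mor(\varphi)<\varepsilon_*$, the following holds for some constants $R_0\geq\sqrt{12n}$ and $C$ depending only on $n,N,\varphi$. Every suitable solution coming out of $u_0$ is smooth near $\{|x|\geq R_0\sqrt t\}$, and on this set
\[
\mu=e(u)\,dx\,dt,\qquad c_Nt|\nabla u|^2\leq\frac1{16},\qquad \sqrt t|\nabla u|+t|\partial_tu|\leq C.
\]
\end{lemma}

\begin{proof}
Let $J(x):=\int_{B(x,1)}|\nabla u_0|^2$. For $|x|>2$, polar coordinates give
\[
J(x)\leq2(|x|+1)^{n-3}\int_{\Sp^{n-1}\cap B(x/|x|,\,2/|x|)}|\nabla\varphi|^2.
\]
So $J$ is bounded and $\limsup_{|x|\to\infty}J(x)\leq2^{n-2}\mor(\varphi)$. Since $I(x_0)\leq C(n)\int e^{-|x-x_0|}J(x)\,dx$, there is $R_0$ such that $I(x_0)\leq C(n)\varepsilon_*$ for $|x_0|\geq R_0$.

By scaling, it suffices to consider points $(x_0,1)$ with $|x_0|\geq R_0$. By \eqref{en1}, $\mu(P_{1/2}(x_0,1))\leq C(n)\varepsilon_*$. If $\varepsilon_*$ is small, (S3) applies and $|\nabla u|\leq2$ inside $P_{1/4}(x_0,1)$. Interior parabolic estimates then bound $\partial_tu(x_0,1)$. Bochner's formula gives $(\partial_t-\Delta)e(u)\leq C(n,N)e(u)$ in this cylinder, and the mean value inequality gives $e(u)(x_0,1)\leq C(n,N)\varepsilon_*$. It remains to decrease $\varepsilon_*$.
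\end{proof}

Until the end of Section \ref{sec-ent} we assume $\mor(\varphi)<\varepsilon_*$, and $C$ denotes constants depending only on $n,N,\varphi$. Define the barrier
\[
\psi(y):=|y|^{\frac12-n}e^{-|y|^2/4}.
\]
For smooth links, \cite[Section 2]{Der18} obtains the decay $|y|^{-n}e^{-|y|^2/4}$ for the difference of two solutions, using a potential of size $|y|^{-2}$. Our potential is only small. This costs half a power of $|y|$, which turns out to be harmless.

\begin{prop}\label{prop-decay}
Let $u,\tilde u$ be suitable solutions coming out of $u_0$, and let $v,\tilde v$ be the corresponding solutions of \eqref{resc}. For $|y|\geq R_0$ and all $s,\tilde s\in\R$,
\[
|v(y,s)-\tilde v(y,\tilde s)|\leq C\psi(y),\qquad|\partial_sv(y,s)|\leq C\psi(y).
\]
\end{prop}

\begin{proof}
Let $w:=|v-\tilde v|$. We first show that
\begin{equation}\label{mp}
w\leq\Big(\sup_{\partial B_{R_0}\times\R}\frac w\psi\Big)\psi\qquad\text{on }\{|y|\geq R_0\}\times\R.
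\end{equation}
By \eqref{resc}, \eqref{normal} and Lemma \ref{lem-ext}, wherever $w>0$ in this region,
\[
(\partial_s-\Delta_f)w\leq c_N\big(|\nabla v|^2+|\nabla\tilde v|^2\big)w\leq\frac w8.
\]
On the other hand, since $R_0^2\geq12n$,
\[
\Delta_f\psi=\Big(-\frac14+\frac{3(2n-1)}{4|y|^2}\Big)\psi\leq-\frac\psi8\qquad\text{for }|y|\geq R_0.
\]
Take any $K$ larger than the supremum in \eqref{mp}. Let $g:=(w-K\psi)_+$ for $|y|\geq R_0$, and $g:=0$ elsewhere. Then $g$ is bounded and continuous, and $(\partial_s-\Delta_f)g\leq g/8$ weakly on all of $\R^n\times\R$.

Now view $g$ as a function of $(x,t)$. Since $\partial_s-\Delta_f=t(\partial_t-\Delta_x)$, the function $t^{-1/8}g$ is a subsolution of the heat equation, and it is bounded for $t\geq t_0>0$. Moreover $g\leq|u-u_0|+|\tilde u-u_0|$. For fixed $(x,t)$ and $t_0\to0$, estimate \eqref{en3} gives
\[
t^{-\frac18}g(x,t)\leq t_0^{-\frac18}\big(e^{(t-t_0)\Delta}g(\cdot,t_0)\big)(x)\leq C_{x,t}\,t_0^{-\frac18}\Big(\int e^{-\langle x'\rangle}g(x',t_0)^2dx'\Big)^{\frac12}=O\big(t_0^{\frac38}\big).
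\]
Thus $g=0$, which proves \eqref{mp}.

Translating in $s$ amounts to rescaling the solution, so it preserves suitability. Since $N$ is bounded, the first estimate follows from \eqref{mp}. Next, Lemma \ref{lem-ext} bounds $\partial_sv=t\partial_tu+\frac x2\cdot\nabla u$ on $\partial B_{R_0}\times\R$. Applying \eqref{mp} to $\tilde v=v(\cdot,\cdot+h)$ therefore gives $|v(y,s+h)-v(y,s)|\leq C|h|\psi(y)$. Letting $h\to0$ gives the second estimate.
\end{proof}

\section{A relative entropy for weak solutions}\label{sec-ent}

Let $u$ be a suitable solution. Its energy measure in the variables $(y,s)$ is $\nu_s(E):=t^{1-n/2}\mu_t(\sqrt tE)$, which equals $e(v)\,dy$ if there is no defect. As a background we use a single time slice $b:=u_b(\cdot,1)$ of an arbitrary suitable solution $u_b$ coming out of $u_0$. The choice $u_b=u$ is allowed. Define
\[
\Ent_R(s):=2\int_{B_R}e^fd\nu_s-\int_{B_R}|\nabla b|^2e^fdy.
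\]
If $u$ is smooth and $u_b$ is a smooth expander, the limit of $\Ent_R$ as $R\to\infty$ is the relative entropy of \cite{Der18}, up to the factor $(4\pi)^{n/2}$.

\begin{theo}\label{thm-ent}
For almost every $s$, the limit $\Ent(s):=\lim_{R\to\infty}\Ent_R(s)$ exists and $|\Ent(s)|\leq C$. In the sense of distributions,
\begin{equation}\label{mono}
\frac d{ds}\Ent\leq-2\int_{\R^n}|\partial_sv|^2e^fdy,
\end{equation}
with equality for the smooth solutions of Remark \ref{rk-ex}(a). In particular, \eqref{diss} holds.
\end{theo}

\begin{proof}
We start with the existence of the limit. Let $w:=v(\cdot,s)-b$ and $R_0\leq R<R'$. By Lemma \ref{lem-ext} and an integration by parts,
\[
\Ent_{R'}(s)-\Ent_R(s)=-\int_{B_{R'}\setminus B_R}\langle w,\Delta_f(v+b)\rangle e^f+\Big[\int_{\partial B_\rho}\langle w,\partial_r(v+b)\rangle e^f\Big]_{\rho=R}^{\rho=R'}.
\]
By \eqref{resc}, \eqref{normal} and Proposition \ref{prop-decay},
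\[
|\langle w,\Delta_fv\rangle|\leq|w||\partial_sv|+c_N|w|^2|\nabla v|^2\leq C\psi^2.
\]
The same bound holds with $b$ in place of $v$, because $b$ is a time slice of a suitable solution. The first term is therefore bounded by $C\int_{|y|>R}\psi^2e^f\leq CR^{-1/2}$. Each boundary term is at most $C\rho^{n-1}\psi e^f=C\rho^{-1/2}$. So the limit exists, and
\begin{equation}\label{rate}
|\Ent(s)-\Ent_R(s)|\leq CR^{-1/2},\qquad R\geq R_0.
\end{equation}
Since $|\Ent_{R_0}|\leq C$ by \eqref{en2}, we obtain $|\Ent|\leq C$.

We turn to \eqref{mono}. Let $\chi$ be a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_R(y):=\chi(|y|/R)$ for $R\geq R_0$, and let $0\leq\zeta\in C^\infty_c(\R)$. Define
\[
\Theta:=t^{1-\frac n2}e^{\frac{|x|^2}{4t}},\qquad\eta:=\zeta(\log t)\chi_R(x/\sqrt t),\qquad X:=\frac x{2t},\qquad\theta:=\eta\Theta,\qquad\xi:=\theta X.
\]
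Using $\nabla\Theta=\Theta X$, one computes
\begin{gather*}
\partial_i\theta=\theta X_i+\Theta\partial_i\eta,\qquad\partial_i\xi_j=\frac\theta{2t}\delta_{ij}+\theta X_iX_j+\Theta X_j\partial_i\eta,\\
\partial_t\theta+\dv\xi=\frac\theta t+\frac\Theta t\zeta'\chi_R.
\end{gather*}
Insert this in (S2). The terms $\frac\theta{2t}\M_{ii}$ and $-\frac\theta t\mu$ cancel, and we are left with
\[
\int\theta\,\big(d\M_{00}+2X_i\,d\M_{0i}+X_iX_j\,d\M_{ij}\big)+\int\Theta\partial_i\eta\,\big(d\M_{0i}+X_j\,d\M_{ij}\big)\leq\int\frac\Theta t\zeta'\chi_R\,d\mu.
\]
By (S1), the first integral is at least $\int\theta|\partial_tu+\nabla_Xu|^2dx\,dt$. On the support of $\nabla\eta$, the defect is nonnegative definite and has zero spatial trace by Lemma \ref{lem-ext}. Its entries with indices $ij$ and $0i$ therefore vanish there. In the variables $(y,s)$, the inequality becomes
\[
\iint\zeta\chi_R|\partial_sv|^2e^f+\iint\zeta\langle\nabla_{\nabla\chi_R}v,\partial_sv\rangle e^f\leq\int\zeta'(s)\Big(\int\chi_Re^fd\nu_s\Big)ds.
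\]

By Proposition \ref{prop-decay}, the second term is bounded in absolute value by
\[
C\|\zeta\|_{L^1}R^{-1}\int_{B_{2R}\setminus B_R}\psi e^f\leq C\|\zeta\|_{L^1}R^{-1/2}.
\]
Up to an additive constant independent of $s$, the quantity $2\int\chi_Re^fd\nu_s$ equals $\int_1^2|\chi'(\rho)|\Ent_{\rho R}(s)\,d\rho$. By \eqref{rate}, this is $\Ent(s)+O(R^{-1/2})$. Since $\int\zeta'=0$, letting $R\to\infty$ gives
\[
2\iint\zeta|\partial_sv|^2e^f\leq\int\zeta'\Ent\,ds,
\]
which is \eqref{mono}. For the solutions of Remark \ref{rk-ex}(a), both (S2) and the lower bound for the first integral are equalities, and so is \eqref{mono}. Finally, \eqref{diss} follows from \eqref{mono} and $|\Ent|\leq C$.
\end{proof}

The following statement completes the proof of Theorem \ref{thm-A}.

\begin{theo}\label{thm-conv}
Let $\lambda_i\to0$ or $\lambda_i\to\infty$. Along a subsequence, $u_{\lambda_i}$ converges weakly in $H^1_{loc}(\R^n\times[0,\infty))$ to a suitable expanding solution $u_\infty(x,t)=U(x/\sqrt t)$ coming out of $u_0$. The convergence is locally smooth outside a relatively closed subset of $\{|x|\leq R_0\sqrt t,\ t>0\}$ of locally finite $n$-dimensional parabolic Hausdorff measure. The profile $U$ is smooth outside a compact set of finite $\mathcal H^{n-2}$ measure.
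\end{theo}

\begin{proof}
By Lemma \ref{lem-energy}, the maps $u_{\lambda_i}$ are bounded in $H^1$ on bounded sets, and their measures $\M^{(i)}$ are locally bounded. Pass to a subsequence such that $u_{\lambda_i}\to u_\infty$ weakly in $H^1_{loc}$ and almost everywhere, and $\M^{(i)}\to\M^\infty$ weakly. The limit takes values in $N$ and has trace $u_0$.

The solution of \eqref{resc} associated with $u_{\lambda_i}$ is $v(y,s+2\log\lambda_i)$. By \eqref{diss}, its derivative in $s$ tends to $0$ in $L^2_{loc}$. Hence $u_\infty(x,t)=U(x/\sqrt t)$ for some $U\in H^1_{loc}(\R^n,N)$.

Property (S1) for the limit follows from weak lower semicontinuity and \eqref{en2}. Property (S2) is linear in $\M$, so it passes to the limit. If $\mu^\infty(P_r(z))<\varepsilon_0r^n$, then the same holds for $\mu^{(i)}$ when $i$ is large, because $P_r(z)$ is compact. By (S3) and parabolic estimates, $u_{\lambda_i}$ then converges smoothly inside $P_{r/2}(z)$. This proves (S3) for the limit.

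It remains to show that $u_\infty$ solves the equation weakly. Let $\Sigma\subset\{t>0\}$ be the set of points near which the convergence is not smooth. It is relatively closed, and it lies in $\{|x|\leq R_0\sqrt t\}$ by Lemma \ref{lem-ext}. Each $z\in\Sigma$ satisfies $\mu^\infty(P_r(z))\geq\varepsilon_0r^n$ for all small $r$. By Vitali's lemma, for each $\delta>0$ the set $\Sigma\cap\{1\leq t\leq2\}$ is covered by cylinders of radii $r_j\leq\delta$ with $\sum_jr_j^n\leq C$. The same argument applies on any compact time interval, which bounds the parabolic Hausdorff measure of $\Sigma$.

The time slices $\Sigma_t$ satisfy $\int_1^2\mathcal H^{n-2}_{2\delta}(\Sigma_t)\,dt\leq C\sum_jr_j^n\leq C$. Letting $\delta\to0$, we find $t\in(1,2)$ such that the compact set $S:=\Sigma_t/\sqrt t$ has finite $\mathcal H^{n-2}$ measure. Outside $S$, the map $U$ is a smooth solution of
\begin{equation}\label{static}
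\Delta_fU+A(U)(\nabla U,\nabla U)=0.
\end{equation}
A set of finite $\mathcal H^{n-2}$ measure has zero $2$-capacity \cite[Section 4.7]{EG92}. So there are Lipschitz functions $0\leq\chi_j\leq1$, equal to $1$ near $S$, that tend to $0$ in $H^1$ and almost everywhere. Test \eqref{static} with $(1-\chi_j)\eta$, where $\eta\in C^\infty_c(\R^n,\R^m)$, and let $j\to\infty$. This shows that \eqref{static} holds weakly on $\R^n$. Therefore $u_\infty$ is a weak solution.
\end{proof}

\section{Breathers coming out of singular links}\label{sec-bre}

In this section we prove Theorem \ref{thm-B}. Set $k:=n-1\geq2$. The notation $f$, $\Delta_f$ and $L^2_f=L^2(e^fdy)$ is used on Euclidean spaces of any dimension.

\subsection{A slightly unstable expander}
Let $\gamma:\R\to N$ be a unit speed geodesic with a pair of conjugate points, and let $E_1=\dot\gamma,E_2,\dots,E_d$ be a parallel orthonormal frame along it. Let $\mathsf R(\tau)$ be the symmetric matrix of $\mathrm{Rm}(\cdot,\dot\gamma)\dot\gamma$ at $\gamma(\tau)$ in this frame, so that the Jacobi equation reads $Y''+\mathsf RY=0$. The index form is indefinite on any interval containing both conjugate points in its interior. Hence there is $Y\in C^\infty_c(\R,\R^d)$ with
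\[
\int_\R q(\tau)\,d\tau<0,\qquad q:=|Y'|^2-\langle\mathsf RY,Y\rangle.
\]

Let $H:=e^\Delta(x_1/|\bar x|)$ on $\R^k$, so that $H(\bar x/\sqrt t)$ solves the heat equation with initial value $x_1/|\bar x|$. Then
\[
\Delta_fH=0,\qquad|H|\leq1,\qquad|\nabla H|\leq C\langle\bar y\rangle^{-1},\qquad H(0)=0,\qquad\partial_1H(0)>0.
\]
For $a\geq0$, the map $\gamma(aH(\bar x/\sqrt t))$ is a smooth expanding solution coming out of
\begin{equation}\label{data}
u_0(x):=\gamma\big(ax_1/|\bar x|\big).
\end{equation}
The link of \eqref{data} satisfies item (1) of Theorem \ref{thm-B}, and item (4) holds as well.

Consider the operator
\[
L_a:=\Delta_f+Q_a,\qquad Q_a:=a^2|\nabla H|^2\,\mathsf R(aH),
\]
on $L^2_f(\R^k,\R^d)$. The potential $Q_a$ is bounded and tends to $0$ at infinity. Since $e^{f/2}\Delta_fe^{-f/2}=\Delta-\frac k4-\frac{|\bar y|^2}{16}$, the operator $L_a$ is self-adjoint with discrete spectrum. Let $\kappa(a)$ be its largest eigenvalue.

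\begin{lemma}\label{lem-unst}
There is $a>0$ such that $0<\kappa(a)<\frac14$.
\end{lemma}

\begin{proof}
The potential $Q_a$ depends continuously on $a$ in the uniform norm, so $\kappa$ is continuous. As $\kappa(0)=-k/2$, it suffices to show that $\kappa(a)>0$ for large $a$.

Choose $\zeta\in C^\infty_c(\{\nabla H\neq0\})$ with $\zeta(0)\neq0$, and let $W:=\zeta\,Y(aH)$. The function $\sigma(c):=\int_{\{H=c\}}\zeta^2|\nabla H|e^f$ is continuous and $\sigma(0)>0$. The support of $W$ has measure $O(1/a)$, so the terms of $\int|\nabla W|^2e^f$ that contain $\nabla\zeta$ are $O(1)$. By the co-area formula,
\begin{align*}
\int\big(|\nabla W|^2-\langle Q_aW,W\rangle\big)e^f&=a^2\int\zeta^2|\nabla H|^2q(aH)e^f+O(1)\\
&=a\int_\R q(\tau)\sigma(\tau/a)\,d\tau+O(1).
\end{align*}
The last integral tends to $\sigma(0)\int q<0$ as $a\to\infty$.
\end{proof}

Fix such an $a$, and write $L,Q,\kappa$ for $L_a,Q_a,\kappa(a)$. Let $\Phi\in L^2_f$ be a nonzero solution of $L\Phi=\kappa\Phi$. The function $e^{f/2}|\Phi|$ is in $L^2$ and satisfies $\Delta(e^{f/2}|\Phi|)\geq-Ce^{f/2}|\Phi|$. By the mean value inequality,
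\begin{equation}\label{eig}
|\Phi(\bar y)|\leq Ce^{-|\bar y|^2/8}.
\end{equation}

\subsection{The linearized equation}
On $\R^j$ we have $(e^{\tau\Delta_f}g)(y)=(e^{(e^\tau-1)\Delta}g)(e^{\tau/2}y)$. For $0<\beta<j$, the function $e^{t\Delta}|x|^{-\beta}$ is comparable to $(t+|x|^2)^{-\beta/2}$. It follows that
\begin{equation}\label{OU}
e^{\tau\Delta_f}\langle y\rangle^{-\beta}\leq Ce^{-\beta\tau/2}\langle y\rangle^{-\beta},\qquad0<\beta<j,\quad\tau\geq0.
\end{equation}
For continuous $g:\R^k\to\R^d$, set $\|g\|_*:=\sup\langle\bar y\rangle^{3/2}|g|$. Here $e^{\tau L}g$ denotes the solution of the Cauchy problem that is bounded on finite time intervals. For compactly supported $g$, it agrees with the semigroup on $L^2_f$.

\begin{lemma}\label{lem-semi}
For all $\tau\geq0$, we have $\|e^{\tau L}g\|_*\leq Ce^{\kappa\tau}\|g\|_*$.
\end{lemma}

\begin{proof}
Write $Q=Q'+Q''$, where $Q'$ is smooth and supported in a ball $B$, and $|Q''|\leq\frac14$. Let $L'':=\Delta_f+Q''$. By Kato's inequality and the maximum principle,
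\[
|e^{\tau L}g|\leq e^{C\tau}e^{\tau\Delta_f}|g|,\qquad|e^{\tau L''}g|\leq e^{\tau/4}e^{\tau\Delta_f}|g|.
\]
With \eqref{OU} for $\beta=\frac32<k$, the second bound gives $\|e^{\tau L''}g\|_*\leq Ce^{-\tau/2}\|g\|_*$.

If $g$ is supported in $B$, then $\|e^{\tau L}g\|_{L^2_f}\leq Ce^{\kappa\tau}\|g\|_\infty$. Since $e^{\Delta_f}$ maps $L^2_f$ boundedly to $L^\infty$, the first bound above upgrades this to $\|e^{\tau L}g\|_\infty\leq Ce^{\kappa\tau}\|g\|_\infty$.

For general $g$, we use the two forms of Duhamel's formula:
\[
e^{\tau L}g-e^{\tau L''}g=\int_0^\tau e^{(\tau-\tau')L}Q'e^{\tau'L''}g\,d\tau'=\int_0^\tau e^{(\tau-\tau')L''}Q'e^{\tau'L}g\,d\tau'.
\]
The first gives $\|e^{\tau L}g\|_\infty\leq Ce^{\kappa\tau}\|g\|_*$. Hence $\|Q'e^{\tau L}g\|_*\leq Ce^{\kappa\tau}\|g\|_*$, and the second gives the lemma.
\end{proof}

On $\R^n=\R^k\times\R$, consider the operator and the weights
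\[
\mathcal L:=\Delta_f+Q(\bar y),\qquad\varrho_\beta(y):=\langle\bar y\rangle^{-3/2}\langle y_n\rangle^{-\beta}.
\]
In the variables $(x,t)$, the equation $(\partial_s-\mathcal L)W=F$ reads $(\partial_t-\Delta)W=t^{-1}(QW+F)$. On each cylinder $B(x,\sqrt t)\times[t/2,t]$, the values of $\varrho_\beta$ are uniformly comparable. Interior $L^p$ estimates for the heat equation therefore show that $\nabla W$ is continuous and that
\begin{equation}\label{grad}
|W|+|F|\leq\varrho_\beta\ \text{ on }\R^n\times\R\quad\Longrightarrow\quad|\nabla_yW|\leq C\varrho_\beta.
\end{equation}

Let $\mathcal Y$ be the space of continuous maps $F:\R^n\times\R\to\R^d$ that are periodic in $s$ with period $2\log\Lambda$ and have finite norm $\|F\|_{\mathcal Y}:=\sup|F|/\varrho_{4\kappa}$. Let $\mathcal X$ be the Banach space of maps $Z\in\mathcal Y$ whose spatial derivatives are in $\mathcal Y$, with norm $\sup(|Z|+|\nabla Z|)/\varrho_{4\kappa}$.

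\begin{prop}\label{prop-inv}
There is a bounded linear operator $\mathcal G:\mathcal Y\to\mathcal X$ such that $(\partial_s-\mathcal L)\mathcal GF=F$.
\end{prop}

\begin{proof}
The semigroup $e^{\tau\mathcal L}$ is the composition of $e^{\tau\Delta_f}$, acting in $y_n$, with $e^{\tau L}$, acting in $\bar y$. Suppose $|g|\leq\varrho_{4\kappa}$. Since $4\kappa<1$, estimate \eqref{OU} applies to the first factor with $j=1$ and $\beta=4\kappa$. Applying Lemma \ref{lem-semi} for each fixed $y_n$, we get
\[
|e^{\tau\mathcal L}g|\leq Ce^{-2\kappa\tau}e^{\kappa\tau}\varrho_{4\kappa}=Ce^{-\kappa\tau}\varrho_{4\kappa}.
\]
Thus $\mathcal GF(\cdot,s):=\int_0^\infty e^{\tau\mathcal L}F(\cdot,s-\tau)\,d\tau$ converges. It is periodic, solves the equation, and satisfies $|\mathcal GF|\leq C\|F\|_{\mathcal Y}\varrho_{4\kappa}$. The gradient bound follows from \eqref{grad}.
\end{proof}

With the slower decay $\varrho_{2\kappa}$, the homogeneous equation has periodic solutions. Let $h(\cdot,t):=e^{t\Delta}h_0$ on $\R$, where
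\[
h_0(x_n):=|x_n|^{-2\kappa}\cos\Big(2\pi\frac{\log|x_n|}{\log\Lambda}\Big).
\]
Since $2\kappa<1$, we have $|h|\leq C(t+x_n^2)^{-\kappa}$. Also $h(\Lambda x_n,\Lambda^2t)=\Lambda^{-2\kappa}h(x_n,t)$. Define
\[
W_0:=t^\kappa\,\Phi(\bar x/\sqrt t)\,h(x_n,t).
\]
The factor $t^\kappa\Phi(\bar x/\sqrt t)=e^{\kappa s}\Phi(\bar y)$ is annihilated by $\partial_s-L$, and $h$ solves the heat equation in the remaining variable. Hence $(\partial_s-\mathcal L)W_0=0$. As a function of $(y,s)$, the map $W_0$ has period $2\log\Lambda$ in $s$. By \eqref{eig} and \eqref{grad},
\begin{equation}\label{W0}
|W_0|+|\nabla_yW_0|\leq C\varrho_{2\kappa}.
\end{equation}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem \ref{thm-B}]
The Fermi map $\Psi(X):=\exp_{\gamma(X^1)}\big(\sum_{\alpha\geq2}X^\alpha E_\alpha(X^1)\big)$ is a local diffeomorphism on a neighborhood of the segment $[-a,a]e_1\subset\R^d$. Let $\Gamma$ denote the Christoffel symbols of the pulled back metric. They vanish along the axis. Consequently, along the axis, $\partial_\beta\Gamma^\alpha_{11}=\mathsf R_{\alpha\beta}$.

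We look for a solution of the form
\[
v=\Psi(X),\qquad X:=aH(\bar y)e_1+W,
\]
with $W$ small. Equation \eqref{resc} is equivalent to $\partial_sX=\Delta_fX+\Gamma(X)(\partial_iX,\partial_iX)$. Since $\Delta_fH=0$, this reads
\begin{equation}\label{nonlin}
(\partial_s-\mathcal L)W=\mathcal N(W),\qquad\mathcal N(W):=\Gamma(X)(\partial_iX,\partial_iX)-QW.
\end{equation}
At each point, $\mathcal N(W)$ is a smooth function of $(W,\nabla W)$. By the two properties of $\Gamma$ above, this function vanishes at $(0,0)$ together with its first derivatives. Its second derivatives are bounded near $(0,0)$, uniformly in $y$, because $H$ and $\nabla H$ are bounded. Writing $|W|_1:=|W|+|\nabla W|$, we obtain
\[
\mathcal N(0)=0,\qquad|\mathcal N(W)-\mathcal N(W')|\leq C\big(|W|_1+|W'|_1\big)|W-W'|_1
\]
whenever $|W|_1$ and $|W'|_1$ are small.

Now use \eqref{W0} and $\varrho_{2\kappa}^2\leq\varrho_{4\kappa}\leq\varrho_{2\kappa}\leq1$. For small $\varepsilon>0$ and for $Z,Z'$ in the closed ball of radius $\varepsilon$ in $\mathcal X$,
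\[
\|\mathcal N(\varepsilon W_0+Z)\|_{\mathcal Y}\leq C\varepsilon^2,\qquad\|\mathcal N(\varepsilon W_0+Z)-\mathcal N(\varepsilon W_0+Z')\|_{\mathcal Y}\leq C\varepsilon\|Z-Z'\|_{\mathcal X}.
\]
By Proposition \ref{prop-inv}, the map $Z\mapsto\mathcal G\mathcal N(\varepsilon W_0+Z)$ is a contraction of this ball if $\varepsilon$ is small enough. Let $Z$ be its fixed point. Then $W:=\varepsilon W_0+Z$ solves \eqref{nonlin}, and it is smooth by parabolic regularity. The corresponding $u$ is a smooth solution of the harmonic map flow, and periodicity in $s$ means that $u_\Lambda=u$.

\emph{The initial condition.} Since $|W|_1\leq C\langle\bar y\rangle^{-3/2}$ and $|\nabla H|\leq C\langle\bar y\rangle^{-1}$,
\[
|\nabla_xu|\leq Ct^{-1/2}\langle\bar y\rangle^{-1}=C(|\bar x|^2+t)^{-1/2}.
\]
Moreover $|W|\leq Ct^{3/4}|\bar x|^{-3/2}$ and $|\nabla_xW|\leq Ct^{1/4}|\bar x|^{-3/2}$. So $u(\cdot,t)$ converges to the map \eqref{data} in $C^1_{loc}(\{\bar x\neq0\})$ as $t\to0$. The function $|\bar x|^{-1}$ is in $L^p_{loc}$ for $p<n-1$, and item (2) follows by dominated convergence. If $n\geq4$, we may take $p=2$, so $u$ is suitable by Remark \ref{rk-ex}(a). In that case item (1) also gives $\varphi\in H^1$ and $\mor(\varphi)<\infty$.

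\emph{The solution is not expanding.} View $W$ as a function of $(x,t)$, and fix $\bar y$ with $\Phi(\bar y)\neq0$. For $x_n>0$ we have $|Z|\leq\varepsilon t^{2\kappa}x_n^{-4\kappa}$, and so
\[
\ell(x_n):=\lim_{t\to0}t^{-\kappa}W(\sqrt t\,\bar y,x_n,t)=\varepsilon\,\Phi(\bar y)\,h_0(x_n).
\]
Suppose that $u$ were expanding. Since $d\Psi$ is invertible, we would have $\partial_sW=0$, that is, $W(\lambda x,\lambda^2t)=W(x,t)$ for all $\lambda>0$. This would give $\ell(\lambda x_n)=\lambda^{-2\kappa}\ell(x_n)$ for all $\lambda>0$, which is impossible because $h_0$ changes sign on $(0,\infty)$. This proves item (3).

Finally, $\lambda\mapsto u_\lambda$ is continuous and $u_{\Lambda\lambda}=u_\lambda$. Every blow-up or blow-down of $u$ is therefore equal to $u_\lambda$ for some $\lambda\in[1,\Lambda]$, and none of these is expanding.
\end{proof}

\begin{rk}
The largest eigenvalue of $\mathcal L$ on $L^2_f(\R^n)$ is $\kappa-\frac12<0$. So the expander $\gamma(aH)$ is strictly stable on $\R^n$. The breather is produced by a perturbation that decays only polynomially along the singular axis, which is the behavior that Proposition \ref{prop-decay} excludes when $\mor(\varphi)$ is small.
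\end{rk}

\section{A Pohozaev inequality and existence of expanders}\label{sec-exi}

Let $\varphi\in H^1(\Sp^{n-1},N)$ and $D:=\int_{\Sp^{n-1}}|\nabla\varphi|^2$, so that $\int_{B_\rho}|\nabla u_0|^2=\rho^{n-2}D/(n-2)$. For $R>0$, let $U_R$ minimize $\int_{B_R}|\nabla U|^2e^f$ among the maps in $H^1(B_R,N)$ that agree with $u_0$ on $\partial B_R$. This class contains $u_0$, so a minimizer exists by the direct method. We extend $U_R$ by $u_0$ outside $B_R$ and write $r=|y|$.

\begin{lemma}\label{lem-poho}
For $0<\rho\leq R$,
\begin{equation}\label{poho}
(n-2)\rho^{2-n}\int_{B_\rho}|\nabla U_R|^2+\int_{\R^n\setminus B_\rho}r^{4-n}|\partial_rU_R|^2\leq D.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be a smooth compactly supported function on $[0,\infty)$, constant near $0$. Let $(F_\tau)$ be the flow of the vector field $e^{-f}\xi$, where $\xi:=\eta(r)y$. For $\tau\geq0$, this flow moves points radially outwards. Since $u_0$ is $0$-homogeneous, $U_R\circ F_\tau=u_0$ outside $B_R$, so $U_R\circ F_\tau$ is a competitor.

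Consequently, the weighted energy of $U_R\circ F_\tau$ on a large ball has nonnegative derivative at $\tau=0$:
\[
\int2\partial_i\xi_j\langle\partial_iU_R,\partial_jU_R\rangle-\langle\nabla_yU_R,\nabla_\xi U_R\rangle-|\nabla U_R|^2\dv\xi\ \geq0,
\]
where $\nabla_y=r\partial_r$ is the derivative along the position vector. For our choice of $\xi$, this reads
\[
\int\big((n-2)\eta+r\eta'\big)|\nabla U_R|^2+\big(r^2\eta-2r\eta'\big)|\partial_rU_R|^2\leq0.
\]
By approximation, we may take $\eta=\max(r,\rho)^{2-n}\chi(r)$, where $\chi\geq0$ is a smooth cut-off function equal to $1$ on $[0,R]$. On $B_\rho$, the integrand is at least $(n-2)\rho^{2-n}|\nabla U_R|^2$. On $B_R\setminus B_\rho$, the first coefficient vanishes and the second is at least $r^{4-n}$. Outside $B_R$ we have $\partial_rU_R=0$, and the integral equals $D\int_R^\infty\chi'\,dr=-D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
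By \eqref{poho} and the Cauchy--Schwarz inequality,
\begin{equation}\label{trace}
\|U_R(\rho\,\cdot)-\varphi\|^2_{L^2(\Sp^{n-1})}\leq\Big(\int_\rho^\infty\frac{dr}{r^3}\Big)\int_{\R^n\setminus B_\rho}r^{4-n}|\partial_rU_R|^2\leq\frac D{2\rho^2}.
\end{equation}
The weighted energy is the Dirichlet energy for the metric $e^{2f/(n-2)}g_{\rm eucl}$. We use two classical facts about energy minimizing maps into closed manifolds. A sequence of minimizers with locally bounded energy subconverges strongly in $H^1_{loc}$ to a minimizer \cite{Luc88}. A minimizer is smooth outside a closed set of dimension at most $n-3$ \cite{SU82}.

By \eqref{poho}, a sequence $U_{R_i}$ with $R_i\to\infty$ converges to a map $U$ that is minimizing on every ball and has the stated regularity. In particular, $U$ solves \eqref{static} weakly. It satisfies \eqref{poho} and \eqref{trace} for all $\rho>0$.

Set $u(x,t):=U(x/\sqrt t)$. After rescaling, \eqref{poho} and \eqref{trace} give, for all $\rho,t>0$,
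\[
\int_{B_\rho}|\nabla u(\cdot,t)|^2\leq\int_{B_\rho}|\nabla u_0|^2,\qquad\int_{B_\rho}|u(\cdot,t)-u_0|^2\leq\frac{D\rho^{n-2}}{2(n-2)}\,t.
\]
So $u(\cdot,t)\to u_0$ weakly in $H^1(B_\rho)$ with convergence of the norms, hence strongly. Finally, a change of variables and \eqref{poho} give
\[
\int_0^\infty\!\!\int_{B_\rho}|\partial_tu|^2dx\,dt=\frac{\rho^{n-2}}{2(n-2)}\int_{\R^n}r^{4-n}|\partial_rU|^2\leq\frac{D\rho^{n-2}}{2(n-2)}.
\]
Thus $u$ is a weak solution of \eqref{hmf}.
\end{proof}

\end{document}
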